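# Feedback boundary stabilization to Euler trajectories for Navier–Stokes equations: the inviscid limit with vanishing controls

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given a smooth trajectory of the Euler system in a bounded domain of dimension two or three, issued from a velocity that vanishes on the boundary, we construct a boundary controller under which the Navier–Stokes solution with the same initial velocity converges to that trajectory as the viscosity $\nu$ tends to zero. The amplitude of the control is $O(\nu^\beta)$, for an absolute constant $\beta>0$. The controlled solution is strong, and the convergence holds on any compact time interval on which the Euler solution is smooth.

First, a laminar approximate solution is obtained by a weak suction, compensated by an injection near stagnation points. Next, a finite-dimensional feedback normal to the wall is shown to stabilize the Oseen–Stokes system around this approximate solution, with bounds polynomial in $\nu^{-1}$. The same feedback then applies to the nonlinear system.

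**Contents.** 1. Introduction. 2. Preliminaries. 3. The targeted trajectory: existence of a laminar approximate solution. 4. The Oseen–Stokes system: feedback stabilizing control. 5. Stabilization of the Navier–Stokes system. Appendix.

## 1. Introduction

Consider an incompressible fluid of viscosity $\nu>0$ in a bounded connected domain $\Omega\subset\mathbb R^d$, $d\in\{2,3\}$, with $C^\infty$ boundary $\Gamma$ and outward unit normal $\mathbf n$. With the wall velocity $\zeta$ as a control, its motion in $(0,T)\times\Omega$ is governed by
$$\partial_tu+\langle u\cdot\nabla\rangle u-\nu\Delta u+\nabla p_u=f,\qquad \operatorname{div}u=0,\qquad u|_\Gamma=\zeta. \tag{1.1}$$
Here $f$ is a disturbance. The container is closed, so $\zeta$ must have zero net flux. The no-slip condition is $\zeta=0$. The trajectory we wish to follow is a solution of the Euler system
$$\partial_t\bar u+\langle\bar u\cdot\nabla\rangle\bar u+\nabla\bar p=0,\qquad\operatorname{div}\bar u=0,\qquad\bar u\cdot\mathbf n|_\Gamma=0,\qquad \bar u(0)=u_0. \tag{1.2}$$

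For a fixed viscosity the control of (1.1) is well developed. Finite-dimensional feedbacks that stabilize locally to a nonstationary trajectory were obtained by Barbu, Rodrigues and Shirikyan [1] for internal controls and by Rodrigues [18] for boundary controls. The global controllability problem of J.-L. Lions has just been solved in [9, 12]. These results do not say that a small control suffices when $\nu$ is small. The dependence on $\nu$ of the number of boundary actuators is raised as a question in [18, Section 4.4.1].

Small viscosity is the regime for which flow control was conceived. Its aim, since Prandtl's suction experiment [17], has been to keep the flow close to the inviscid one by a weak action at the wall. With $\zeta=0$ it is a classical open problem whether $u$ converges to $\bar u$ in the energy norm; Kato's criterion [10] gives an equivalent condition on the dissipation. Apart from flows with symmetries, convergence is known only for short times, under analyticity near the wall or Gevrey and concavity assumptions [19, 13, 11, 2, 5]. The obstacles are separation [3] and the instabilities of the boundary layer [7, 8].

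For permeable walls, convergence was proved in [21, 6, 14] with a suction independent of $\nu$, on a time interval short enough for the slip velocity to remain small compared with the suction; see also [23]. The ratio of slip to suction is the Reynolds number of the layer. It tends to infinity when the suction tends to zero, and the suction profile is known to be unstable at large Reynolds numbers (cf. [4]).

We show that a vanishing suction is nevertheless sufficient when it is combined with feedback. The exact formulation of the following result is in Section 5.

**Main Theorem.** *There are absolute constants $\beta>0$ and $m>0$ with the following property. Let $\bar u\in C^\infty([0,T]\times\overline\Omega,\mathbb R^d)$ solve (1.2), with $u_0|_\Gamma=0$. Then, for all sufficiently small $\nu>0$ and with $C$ independent of $\nu$, the following hold.*

(a) *There is a control $\zeta^\nu$ such that (1.1), with $f=0$ and $u(0)=u_0$, has a strong solution $u^\nu$ on $[0,T]$, and*
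$$|\zeta^\nu|_{L^\infty((0,T)\times\Gamma)}+\sup_{0\le t\le T}|u^\nu(t)-\bar u(t)|_{L^2(\Omega)}+\nu\int_0^T|\nabla u^\nu|^2_{L^2(\Omega)}\,dt\le C\nu^\beta. \tag{1.3}$$
*The tangential part of $\zeta^\nu$ vanishes outside a subset of $(0,T)\times\Gamma$ of measure at most $C\nu^\beta$.*

(b) *There is a causal linear feedback $\mathcal K$, with values in a space of normal vector fields on $\Gamma$ of dimension $M\le C\nu^{1-d}$, with the following property. Let $v_0\in H^1_0(\Omega,\mathbb R^d)$ be divergence free, and let $|v_0|_{H^1}+|f|_{L^2((0,T)\times\Omega)}\le\nu^m$. Then (1.1), with $u(0)=u_0+v_0$ and $\zeta=\zeta^\nu+\mathcal K(u-u^\nu)$, has a unique strong solution, and $(u,\zeta)$ still satisfies (1.3).*

Thus the inviscid limit holds for every smooth no-slip datum, in every smooth container and on the whole life span of the Euler solution, after a uniformly vanishing change of the boundary values. The initial datum is not modified, and part (a) involves no body force. In two dimensions $T$ is arbitrary. In three dimensions the existence of a strong solution up to time $T$ is part of the conclusion.

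We do not prove the inviscid limit for $\zeta=0$. Also, in contrast with [18], the control acts on the whole wall and the time horizon is finite.

The proof has three ingredients.

1. A suction of size $\epsilon$, with $\sqrt\nu\ll\epsilon\ll1$, produces an attached exponential layer. The removed fluid must be put back, and this can be done at small cost near a point of the wall where $\bar u$ vanishes. Such a point exists at every instant.
2. For the exponential profile, Rayleigh's weight $1/|U''|$ is also the weight that symmetrizes the suction–diffusion operator. With the normal velocity at the wall left free, this makes the Orr–Sommerfeld equation dissipative at every Reynolds number.
3. The flat solutions so obtained can be glued along a curved wall and an unsteady flow. They cancel the dangerous term in the energy estimate.

Several earlier ideas enter here. Rayleigh's weight is used together with a vanishing-vorticity wall condition in [5]. Weighted spaces for the suction profile appear in [16]. Actuating only an intermediate band of wave numbers is the strategy of [22] for channel flow. Freezing coefficients in a noncharacteristic layer is standard; see [15].

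Section 2 fixes the parameters and locates the injection. Section 3 builds the approximate solution. Section 4 constructs the feedback for the linearized system, and Section 5 treats the nonlinear one. The Appendix proves an estimate for the linearized Euler system.

**Notation.** We put $Q=(0,T)\times\Omega$ and $\Sigma=[0,T]\times\Gamma$, and write $|\cdot|_X$ for the norm of a space $X$. Constants $C$ may depend on $\Omega$, $T$, $\bar u$ and the integers $q$, $N$ introduced below, but not on $\nu$. We fix a smooth $\eta:[0,\infty)\to[0,1]$, equal to $1$ on $[0,1]$ and supported in $[0,2)$.

## 2. Preliminaries

### 2.1. Functional spaces

Let $H^s_{\rm div}$ be the space of divergence free fields in $H^s(\Omega,\mathbb R^d)$, let $V=H^1_{\rm div}\cap H^1_0$, and set
$$\mathcal X=L^2((0,T),H^2_{\rm div})\cap H^1((0,T),L^2)\subset C([0,T],H^1_{\rm div}).$$
A *strong solution* is a solution in $\mathcal X$.

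We use two classical facts [20]. For $\nu\le1$, $z_0\in V$ and $F\in L^2(Q)$, the Stokes system $\partial_tz-\nu\Delta z+\nabla p=F$, $z|_\Gamma=0$, $z(0)=z_0$ has a unique solution in $\mathcal X$, and
$$|z|_{\mathcal X}\le C\nu^{-1}\big(|z_0|_{H^1}+|F|_{L^2(Q)}\big). \tag{2.1}$$
By the Sobolev inequalities,
$$|\langle v\cdot\nabla\rangle v'|_{L^2}\le C\min\big\{|v|_{H^2}|v'|_{H^1},\ |v|_{H^1}|v'|_{H^2}\big\}. \tag{2.2}$$

An operator is *causal* if, for every $t$, its output on $(0,t)$ depends only on its input on $(0,t)$.

**Lemma 2.1.** *If $\mathcal A:L^2((0,T),H^1_{\rm div})\to\mathcal X$ is linear, bounded and causal, then $1+\mathcal A$ has a bounded causal inverse on $L^2((0,T),H^1_{\rm div})$.*

*Proof.* By causality, $|\mathcal Az(t)|_{H^1}^2\le K\int_0^t|z|^2_{H^1}$ for some $K$. Hence the norm of $\mathcal A^j$ is at most $((KT)^j/j!)^{1/2}$, and the Neumann series converges. ∎

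### 2.2. Parameters and coordinates

Let $q\ge3$ be an integer, to be fixed in Section 4, and put
$$\beta=\frac1{10(q+1)},\qquad r=\nu^\beta,\qquad\epsilon=r^{10},\qquad\delta=\epsilon^q,\qquad\text{so that}\quad\nu=\epsilon\delta .$$
Here $r$ is the size of the injection spot, $\epsilon$ is the suction velocity, and $\delta$ is the thickness of the layer.

For a family of smooth functions on $\overline Q$ or $\Sigma$, we write $g=O_r(\mu)$ if $|g|_{C^k}\le C_k\mu r^{-k}$ for every $k\ge0$.

Let $y=\operatorname{dist}(x,\Gamma)$. Choose $y_0>0$ such that $x=\sigma-y\,\mathbf n(\sigma)$ defines coordinates $(\sigma,y)\in\Gamma\times[0,3y_0]$, with volume element $J\,d\sigma\,dy$. In this collar we put $\mathbf e=\nabla y$, $v_y=v\cdot\mathbf e$ and $v_\tau=v-v_y\mathbf e$. Derivatives act on Cartesian components, so $\partial_y$ preserves tangential fields.

### 2.3. The injection region

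**Lemma 2.2.** *For every $t\in[0,T]$, the field $\bar u(t)$ vanishes at some point of $\Gamma$.*

*Proof.* The flow $\Phi_t$ of $\bar u$ preserves $\Gamma$. Differentiating in time and using (1.2) gives Weber's formula
$$(D\Phi_t)^\top\bar u(t,\Phi_t)=u_0+\nabla S_t,\qquad S_t=\int_0^t\big(\tfrac12|\bar u|^2-\bar p\big)(s,\Phi_s)\,ds .$$
At a maximum point $\sigma$ of $S_t|_\Gamma$ the right-hand side is normal to $\Gamma$, because $u_0(\sigma)=0$. So $\bar u(t,\Phi_t(\sigma))$ is orthogonal to the tangent space of $\Gamma$ at $\Phi_t(\sigma)$. Since it is also tangent, it is zero. ∎

**Lemma 2.3.** *There are smooth functions $\chi=O_r(1)$, with values in $[0,1]$, and $\rho=O_r(r^{-2})$ on $\Sigma$ such that:*

(i) *$\int_\Gamma\rho(t)\,d\sigma=0$ for all $t$, and $\rho=0$, $\chi=1$ for $t\le r$;*

(ii) *$\rho=1$ on $\Sigma_1:=\operatorname{supp}(1-\chi)$;*

(iii) *$\operatorname{supp}\chi$ has measure at most $Cr$, and $|\bar u|\le Cr$ on it.*

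*Proof.* Let $n=\lceil T/r\rceil$ and $t_j=jT/n$, and let $\sigma_j\in\Gamma$ be a zero of $\bar u(t_j)$. Take a partition of unity $\vartheta_j=O_r(1)$ on $[0,T]$, with $\vartheta_j$ supported in $|t-t_j|\le r$. Take $m_j=O_r(r^{1-d})$ on $\Gamma$, of integral one and supported in $|\sigma-\sigma_j|\le r$. Put
$$\rho(t,\sigma)=\big(1-\eta(t/r)\big)\Big(1-|\Gamma|\sum_j\vartheta_j(t)m_j(\sigma)\Big).$$
Then $\rho=1$ outside the set
$$Z=\{t\le2r\}\cup\bigcup_j\{|t-t_j|\le r,\ |\sigma-\sigma_j|\le r\}.$$
By mollification, choose $\chi$ equal to $1$ on the $r$-neighbourhood of $Z$ and supported in its $2r$-neighbourhood. The latter has measure at most $C(r+nr^d)\le Cr$. The bound on $\bar u$ holds because $\bar u$ is Lipschitz and vanishes on $\{0\}\times\Gamma$ and at the points $(t_j,\sigma_j)$. ∎

## 3. The targeted trajectory: existence of a laminar approximate solution

We write $g\in\mathcal B(\mu)$ if $g$ is smooth on $\overline Q$, is supported in $\{(t,\sigma)\in\Sigma_1,\ y\le2y_0\}$, and satisfies
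$$|\partial_{t,\sigma}^\alpha\partial_y^jg|\le C_{\alpha,j,s}\,\mu\,r^{-|\alpha|}\delta^{-j}e^{-sy/\delta}\qquad\text{for all }\alpha,\ j\text{ and all }s<1 .$$

**Theorem 3.1.** *Let $N\ge1$. For small $\nu$ there are a smooth divergence free field $\hat u=w+b$, with $\hat u(0)=u_0$, and a smooth $\hat p$ such that*
$$\hat f:=\partial_t\hat u+\langle\hat u\cdot\nabla\rangle\hat u-\nu\Delta\hat u+\nabla\hat p\quad\text{satisfies}\quad|\hat f|_{L^\infty(Q)}\le C\nu^N .$$
*Moreover, with $a=(1-\chi)\,w_\tau|_\Sigma$,*
$$w=\bar u+O_r(r^5),\qquad w\cdot\mathbf n|_\Sigma=\epsilon\rho,\qquad b+\eta(y/y_0)e^{-y/\delta}a\in\mathcal B\big(\delta/(\epsilon r)\big), \tag{3.1}$$
$$\hat u|_\Sigma=\chi w_\tau+\big(\epsilon\rho+O_r(\delta/r)\big)\mathbf n . \tag{3.2}$$

The normal velocity created by the layer is left in the control. For this reason the layer has no effect on the outer flow $w$, at any order.

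### 3.1. Auxiliary results

The first lemma is proved in the Appendix.

**Lemma 3.2.** *Let $F$ be smooth on $\overline Q$. Let $g$ be smooth on $\Sigma$, with $g(0)=0$ and $\int_\Gamma g(t)\,d\sigma=0$ for all $t$. Then*
$$\partial_tz+\langle\bar u\cdot\nabla\rangle z+\langle z\cdot\nabla\rangle\bar u+\nabla p=F,\qquad\operatorname{div}z=0,\qquad z\cdot\mathbf n|_\Sigma=g,\qquad z(0)=0$$
*has a smooth solution, linear in $(F,g)$, with $|z|_{C^k}\le C_k(|F|_{C^{k+3}}+|g|_{C^{k+3}})$ for all $k$. In particular, data in $O_r(\mu)$ give $z=O_r(\mu r^{-3})$.*

The following rules are immediate from the definition of $\mathcal B$. Multiplication by $O_r(\mu')$ or $\mathcal B(\mu')$ maps $\mathcal B(\mu)$ into $\mathcal B(\mu\mu')$. The derivatives $\partial_{t,\sigma}$ map it into $\mathcal B(\mu/r)$, and $\partial_y$ maps it into $\mathcal B(\mu/\delta)$. Multiplication by $y$ and the integral $\int_y^\infty$ map it into $\mathcal B(\mu\delta)$. An element of $\mathcal B(\mu)$ supported in $y\ge y_0$ belongs to $\mathcal B(\mu\delta^k)$ for every $k$.

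For a tangential field $c\in\mathcal B(\mu)$, put
$$\mathcal Dc=c+\Big(J^{-1}\int_y^\infty J\operatorname{div}c\,dy'\Big)\mathbf e .$$
This field is divergence free. Since $\operatorname{div}c$ contains no normal derivative, $(\mathcal Dc)_y\in\mathcal B(\mu\delta/r)$. Given $w$, we write
$$\mathcal R(c)=\partial_tb+\langle(w+b)\cdot\nabla\rangle b+\langle b\cdot\nabla\rangle w-\nu\Delta b,\qquad b=\mathcal Dc .$$

**Lemma 3.3.** *Let $w=O_r(1)$ satisfy $w_y=-\epsilon$ on $\Sigma_1$. Let $c\in\mathcal B(1)$ and $c'\in\mathcal B(\mu)$ be tangential, with $\mu\le1$. Then*
$$\mathcal R(c+c')-\mathcal R(c)+(\nu\partial_y^2+\epsilon\partial_y)c'\in\mathcal B(\mu/r).$$

*Proof.* With $b=\mathcal Dc$ and $b'=\mathcal Dc'$, the difference $\mathcal R(c+c')-\mathcal R(c)$ equals
$$\partial_tb'+\langle w\cdot\nabla\rangle b'+\langle(b+b')\cdot\nabla\rangle b'+\langle b'\cdot\nabla\rangle(w+b)-\nu\Delta b' .$$
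The first, third and fourth terms are in $\mathcal B(\mu/r)$. Indeed, each normal derivative of $b$ or $b'$ in them is multiplied by $b_y$ or $b'_y$, which carries a factor $\delta/r$.

Over $\Sigma_1$ we have $w_y=-\epsilon+y\,O_r(1/r)$. So the second term is $-\epsilon\partial_yb'$ modulo $\mathcal B(\mu/r)$. Since $\nu/\delta\le1$ and $\nu/r^2\le1$, the last term is $-\nu\partial_y^2b'$ modulo $\mathcal B(\mu)$. Finally, $(\nu\partial_y^2+\epsilon\partial_y)(b'-c')\in\mathcal B(\mu\epsilon/r)$. ∎

### 3.2. Proof of Theorem 3.1

*Step 1: the outer flow.* Put $F(z)=\nu\Delta(\bar u+z)-\langle z\cdot\nabla\rangle z$ and $z^0=0$. Let $z^{j+1}$ be the solution given by Lemma 3.2 for the data $(F(z^j),\epsilon\rho)$. Since $\epsilon\rho=O_r(r^8)$, we have $z^1=O_r(r^5)$.

If $z,z'=O_r(r^5)$ and $z-z'=O_r(\mu)$, then $F(z)-F(z')=O_r(\mu r^4)$. By induction, $z^j-z^{j-1}=O_r(r^{4+j})$. Up to a gradient, the Navier–Stokes residual of $w=\bar u+z^j$ is
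$$F(z^{j-1})-F(z^j)=O_r(r^{8+j}).$$
We fix $j$ such that $r^{8+j}\le\nu^N$. By Lemma 2.3(ii), $w_y=-\epsilon$ on $\Sigma_1$.

*Step 2: the layer.* Start with $c=-\eta(y/y_0)e^{-y/\delta}a\in\mathcal B(1)$ and $\pi=0$. Since $(\nu\partial_y^2+\epsilon\partial_y)e^{-y/\delta}=0$, Lemma 3.3 gives $\mathcal R(c)\in\mathcal B(1/r)$.

Suppose that $F=\mathcal R(c)+\nabla\pi\in\mathcal B(\mu)$, with $c\in\mathcal B(1)$ and $\mu\le1/r$. Define
$$c'=-\frac{\eta(y/y_0)}\nu\int_0^ye^{-(y-y')/\delta}\int_{y'}^\infty F_\tau\,dy''\,dy',\qquad\pi'=\int_y^\infty F_y\,dy' .$$
Then $c'\in\mathcal B(\mu\delta/\epsilon)$ and $c'|_\Sigma=0$. Modulo $\mathcal B(\mu\delta/r)$ we have
$$(\nu\partial_y^2+\epsilon\partial_y)c'=F_\tau,\qquad\nabla\pi'=-F_y\mathbf e .$$
By Lemma 3.3,
$$\mathcal R(c+c')+\nabla(\pi+\pi')\in\mathcal B\big(\mu\delta/(\epsilon r)\big)\subset\mathcal B(\mu r).$$
After finitely many such corrections the residual is $O(\nu^N)$, and we take $b=\mathcal Dc$.

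The sum of the corrections is in $\mathcal B(\delta/(\epsilon r))$ and vanishes on $\Sigma$. So $b_\tau|_\Sigma=-a$, while $b_y\in\mathcal B(\delta/r)$. This gives (3.1) and (3.2). Finally, $b=0$ for $t\le r$, so $\hat u(0)=u_0$. ∎

By (3.1), (3.2) and Lemma 2.3(iii),
$$|\hat u|_{L^\infty(\Sigma)}+\sup_t|\hat u-\bar u|_{L^2(\Omega)}+\nu|\nabla\hat u|^2_{L^2(Q)}\le C\big(r+\sqrt\delta+\nu/\delta\big)\le Cr. \tag{3.3}$$

## 4. The Oseen–Stokes system: feedback stabilizing control

Let $\mathcal Lv=\partial_tv+\langle\hat u\cdot\nabla\rangle v+\langle v\cdot\nabla\rangle\hat u-\nu\Delta v$. In this section we prove the following.

**Theorem 4.1.** *There are absolute constants $q$ and $m_0\ge1$ such that, for every $N$ and all small $\nu$, the following holds. There are a space $E_M$ of smooth normal fields on $\Gamma$ with zero flux, of dimension $M\le C\nu^{1-d}$, and a bounded causal linear operator*
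$$\mathcal K:L^2((0,T),H^1_{\rm div})\to H^1((0,T),E_M)$$
*such that, for all $v_0\in V$ and $f\in L^2(Q)$, the system*
$$\mathcal Lv+\nabla p=f,\qquad\operatorname{div}v=0,\qquad v|_\Gamma=\mathcal Kv,\qquad v(0)=v_0 \tag{4.1}$$
*has a unique solution in $\mathcal X$. This solution depends causally on $f$, and*
$$|v|_{\mathcal X}+|\mathcal Kv|_{C([0,T],C^1(\Gamma))}\le C\nu^{-m_0}\big(|v_0|_{H^1}+|f|_{L^2(Q)}\big). \tag{4.2}$$

### 4.1. Some auxiliary results

We write $\overline C$ for any quantity of the form $C\epsilon^{-l}$, where **$l$ is an absolute constant, in particular independent of $q$**. We also put
$$L=\delta^{-1/2},\qquad\kappa=c_0\epsilon,$$
where $c_0\in(0,\frac12)$ will be chosen independently of $\nu$.

Until Step 5 below we work in the variables $(t,x)/\delta$, without renaming the functions. The domain becomes $\Omega^\delta=\delta^{-1}\Omega$, with boundary $\Gamma^\delta$. The final time becomes $T/\delta$, and the viscosity in $\mathcal L$ becomes $\epsilon$.

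By (3.1), $\hat u=w$ outside the collar $\{y\le2y_0/\delta\}$. In the collar, $\hat u=w-e^{-y}a+b_1$. Moreover
$$|w|+|a|\le C,\qquad|\nabla_{t,x}w|\le C\delta,\qquad|\nabla_{t,\sigma}a|\le\overline C\delta,\qquad|b_1|+|\nabla b_1|\le\overline C\delta e^{-y/2}. \tag{4.3}$$
So the only large term in the energy estimate comes from the part $e^{-y}v_ya$ of $\langle v\cdot\nabla\rangle\hat u$.

If $z$ vanishes on $\Gamma^\delta$, then $|z(\sigma,y)|^2\le y\int_0^y|\partial_yz|^2$. This gives, on every normal segment $(0,Y)$, the Hardy inequality
$$\int_0^Ye^{-\lambda y}|z|^2\,dy\le\lambda^{-2}\int_0^Y|\partial_yz|^2\,dy,\qquad\lambda>0. \tag{4.4}$$

We now consider a flat layer. Let $\mathbb H=(\mathbb R/8L\mathbb Z)^{d-1}\times(0,\infty)$, with points $(X,y)$. Let $P$ be the projection onto the Fourier modes $e^{i\xi\cdot X}$ with $\kappa\le|\xi|\le1/\kappa$. For functions on $(0,t)\times\mathbb H$, put
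$$\|g\|=|e^{\kappa y/2}g|_{L^2},\qquad[\![g]\!]=\|(g,\nabla g,\nabla^2g,\partial_tg)\| .$$
For bounded constant vectors $A,\mathsf a\in\mathbb R^{d-1}$, let $U(y)=(A-e^{-y}\mathsf a,-\epsilon)$ and
$$\mathcal L_U\mathsf v=\partial_t\mathsf v+\langle U\cdot\nabla\rangle\mathsf v+\langle\mathsf v\cdot\nabla\rangle U-\epsilon\Delta\mathsf v .$$

**Lemma 4.2.** *There is a causal linear map $\varphi\mapsto(\mathsf v,\mathsf p)$ such that $P\mathsf v=\mathsf v$,*
$$\mathcal L_U\mathsf v+\nabla\mathsf p=-e^{-y}(P\varphi)\,(\mathsf a,0),\qquad\operatorname{div}\mathsf v=0,\qquad\mathsf v_\tau|_{y=0}=0,\qquad\mathsf v(0)=0, \tag{4.5}$$
*and, uniformly in $t$ and $L$,*
$$[\![\mathsf v]\!]+\|(\mathsf p,\nabla\mathsf p)\|\le\overline C\,|e^{-y/2}(\varphi,\partial_y\varphi)|_{L^2((0,t)\times\mathbb H)} .$$

*Proof.* By Parseval's identity it suffices to treat one mode, with $k=|\xi|\in[\kappa,1/\kappa]$. Primes denote $\partial_y$. Put $\alpha=\xi\cdot\mathsf a$, $\psi=\mathsf v_y$ and
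$$\mathcal M=\partial_t+i\xi\cdot(A-e^{-y}\mathsf a)-\epsilon(\partial_y^2+\partial_y-k^2).$$
The system reads
$$\mathcal M\mathsf v_\tau+e^{-y}(\psi+\varphi)\mathsf a+i\xi\,\mathsf p=0,\qquad\mathcal M\psi+\mathsf p'=0,\qquad i\xi\cdot\mathsf v_\tau+\psi'=0 .$$
We look for a solution of the form
$$\mathsf v_\tau=ik^{-2}\psi'\xi+S,\quad S\cdot\xi=0,\qquad k^2\mathsf p=-\mathcal M\psi'+i\alpha e^{-y}(\psi+\varphi). \tag{4.6}$$
Then the divergence condition and the $\xi$-component of the first equation hold.

Let $\phi=\psi''-k^2\psi$ and $\mathsf a^\perp=\mathsf a-k^{-2}\alpha\xi$. Since $\partial_y\mathcal M=\mathcal M\partial_y+i\alpha e^{-y}$, the remaining equations are the Orr–Sommerfeld and Squire equations
$$\mathcal M\phi+i\alpha e^{-y}\psi=i\alpha(e^{-y}\varphi)',\qquad\mathcal MS=-e^{-y}(\psi+\varphi)\mathsf a^\perp .$$
For $d=2$ the second one is absent. We impose zero initial values and
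$$\psi'=0,\qquad\phi=0,\qquad S=0\qquad\text{at }y=0 .$$
The wall value of $\psi$ is left free. Thus $\psi=\mathcal G\phi$, where $\mathcal G$ has the real symmetric kernel
$$-\frac1{2k}\big(e^{-k|y-y'|}+e^{-k(y+y')}\big).$$
The function $\tilde\phi=e^{y/2}\phi$ vanishes at $y=0$ and must solve
$$\partial_t\tilde\phi+\epsilon\big(-\partial_y^2+k^2+\tfrac14\big)\tilde\phi+iB\tilde\phi=i\alpha e^{y/2}(e^{-y}\varphi)'=:g, \tag{4.7}$$
where
$$B=\xi\cdot(A-e^{-y}\mathsf a)+\alpha\,e^{-y/2}\mathcal G\,e^{-y/2}.$$

The operator $B$ is **self-adjoint** on $L^2(0,\infty)$, with norm at most $C(k+1/k)\le\overline C$. So (4.7) has a unique solution, and $B$ drops out of the energy identity. This yields $\frac\epsilon4|\tilde\phi|_{L^2}\le|g|_{L^2}$, with norms over $(0,t)\times(0,\infty)$.

Moving $iB\tilde\phi$ to the right and using the $L^2$ regularity of the Dirichlet heat equation, we bound $\partial_t\tilde\phi$, $\tilde\phi'$ and $\tilde\phi''$ by $\overline C|g|_{L^2}$. Also $|g|_{L^2}\le\overline C|e^{-y/2}(\varphi,\varphi')|_{L^2}$.

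Since $k\ge\kappa$, Young's inequality for convolutions gives
$$k^2\|\mathcal Gh\|+k\|(\mathcal Gh)'\|\le8\|h\| .$$
As $\psi''=\phi+k^2\psi$, this bounds $\psi,\psi',\psi'',\psi''',\partial_t\psi$ and $\partial_t\psi'$ in the norm $\|\cdot\|$.

Next, $e^{y/2}S$ solves an equation like (4.7), without the term containing $\mathcal G$ and with right-hand side $-e^{-y/2}(\psi+\varphi)\mathsf a^\perp$. So it obeys the same estimates as $\tilde\phi$. The bounds for $\mathsf v$ and $\mathsf p$ now follow from (4.6) and $\mathsf p'=-\mathcal M\psi$, each derivative in $X$ costing a factor $k\le\overline C$.

The modes $\pm\xi$ are conjugate, so the solution is real when $\varphi$ is. ∎

### 4.2. Proof of Theorem 4.1

We shall write $v=z+\mathcal Wz$, where $z$ vanishes on the wall and $\mathcal Wz$ cancels the large term generated by $z$.

*Step 1: the cells.* Let $\{\sigma_i\}$ be a maximal $L$-separated subset of $\Gamma^\delta$, and let $t_n=nL\in[0,T/\delta]$. Choose smooth functions $\theta^0_n(t)$ and $\theta^1_i(\sigma)$, supported at distance less than $2L$ from $t_n$ and $\sigma_i$, whose derivatives of order $k$ are $O(L^{-k})$, and such that
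$$\sum_n(\theta_n^0)^2=1,\qquad\sum_i(\theta_i^1)^2=1 .$$
For $j=(n,i)$, put $\theta_j=\theta^0_n\theta^1_i\,\eta(y/L)$.

Near $\sigma_i$, parametrize $\Gamma^\delta$ by the orthogonal projection $X$ onto its tangent plane, and let $\Psi_i(X,y)=\sigma(X)-y\,\mathbf n(\sigma(X))$. The cell
$$D_j=\{|t-t_n|<2L,\ |X|<2L,\ 0<y<2L\}$$
is identified with its image under $\Psi_i$. These images have bounded overlap.

We use Cartesian axes adapted to the tangent plane and the inward normal at $\sigma_i$. Since the curvature is $O(\delta)$ and $\delta L=L^{-1}$, the matrix $G=D\Psi_i$ satisfies
$$G=I+O(L^{-1}),\qquad|\nabla G|+|\nabla^2G|\le C\delta\qquad\text{in }D_j. \tag{4.8}$$
The Piola transforms
$$\tilde z=(\det G)\,G^{-1}(z\circ\Psi_i),\qquad W^\sharp=\big((\det G)^{-1}GW\big)\circ\Psi_i^{-1}$$
preserve divergence free fields and the splitting into tangential and normal parts. In particular $\tilde z_y=(\det G)z_y$.

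Let $a_j=a(t_n,\sigma_i)$. Let $U_j$ be the flat profile with $(\mathsf a,0)=a_j$ and $(A,0)=w_\tau(t_n,\sigma_i)$. If $a_j\ne0$, then $w_y(t_n,\sigma_i)=-\epsilon$ by Lemma 2.3(ii). In that case (4.3) and (4.8) give
$$|\hat u\circ\Psi_i-U_j|+|\nabla(\hat u\circ\Psi_i-U_j)|\le\overline CL^{-1}\qquad\text{in }D_j. \tag{4.9}$$

*Step 2: the operator $\mathcal W$ and the control space.* Let $z\in L^2((0,T/\delta),H^1_{\rm div}(\Omega^\delta))$. Regard $\varphi_j=\theta_j\tilde z_y$ as a function on $\mathbb H$. Let $(\mathsf v_j,\mathsf p_j)$ be given by Lemma 4.2 for $U_j$ and $\varphi_j$; this pair is zero if $a_j=0$. Put
$$W_j=\theta_j\mathsf v_j+(0,h_j),\qquad h_j=\int_y^\infty\nabla\theta_j\cdot\mathsf v_j\,dy',$$
$$\mathcal Wz=\sum_jW_j^\sharp,\qquad\mathcal Pz=\sum_j(\theta_j\mathsf p_j)\circ\Psi_i^{-1}.$$
Each $W_j$ is divergence free and supported in $\overline{D_j}$. It vanishes at $t=0$, and its tangential trace is zero. Since $\|\int_y^\infty g\|\le2\kappa^{-1}\|g\|$, we have
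$$[\![h_j]\!]\le\overline CL^{-1}[\![\mathsf v_j]\!]. \tag{4.10}$$
So $\mathcal W$ and $\mathcal P$ are linear and causal, and
$$|(\mathcal Wz,\nabla\mathcal Wz,\nabla^2\mathcal Wz,\partial_t\mathcal Wz,\nabla\mathcal Pz)|_{L^2}\le\overline C\,|(z,\nabla z)|_{L^2}. \tag{4.11}$$

Integrating $\operatorname{div}W_j=0$ in $y$ gives the normal trace:
$$W_{j,y}|_{y=0}=\theta^0_n\operatorname{div}_X\Big(\theta^1_i\int_0^\infty\eta(y/L)\,\mathsf v_{j,\tau}\,dy\Big). \tag{4.12}$$
Hence $\mathcal Wz|_{\Gamma^\delta}$ takes its values in the span $E_M$ of the real and imaginary parts of the fields
$$(\det G)^{-1}\partial_{X_s}\big(\theta_i^1e^{i\xi\cdot X}\big)\,\mathbf n,\qquad 1\le s\le d-1,\quad\kappa\le|\xi|\le1/\kappa .$$
These fields have zero flux. There are $O((\delta L)^{1-d})$ indices $i$ and $O((L/\kappa)^{d-1})$ frequencies, so
$$M\le C(\delta\kappa)^{1-d}\le C\nu^{1-d}.$$

*Step 3: the frequencies that are not actuated.* Suppose now that $z|_{\Gamma^\delta}=0$. In Steps 3 and 4, all space-time norms are taken over times in $(0,t)$, for an arbitrary $t$. Put $d_j=|\nabla z|_{L^2(D_j)}$, so that $\sum_jd_j^2\le C|\nabla z|^2_{L^2}$. By (4.4),
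$$|e^{-y/2}(\varphi_j,\nabla\varphi_j)|_{L^2}\le Cd_j. \tag{4.13}$$
We claim that
$$|e^{-y/2}(1-P)\varphi_j|_{L^2}\le C(\kappa+L^{-1})d_j, \tag{4.14}$$
with $C$ independent of $c_0$.

For the frequencies $|\xi|>1/\kappa$ this follows from (4.13). For $|\xi|<\kappa$ we use incompressibility:
$$\partial_y\varphi_j=-\operatorname{div}_X(\theta_j\tilde z_\tau)+\nabla\theta_j\cdot\tilde z,\qquad\varphi_j|_{y=0}=0 .$$
The $L^2_{t,X}$-norm of $\tilde z$ over the section of $D_j$ at height $y$ is at most $Cy^{1/2}d_j$. So the low frequency part of $\varphi_j$ at height $y$ has $L^2_{t,X}$-norm at most $C(\kappa+L^{-1})y^{3/2}d_j$. This proves (4.14).

*Step 4: the cancellation.* Define
$$\mathcal Sz=\langle z\cdot\nabla\rangle\hat u+\mathcal L\mathcal Wz+\nabla\mathcal Pz .$$
We compare $\mathcal L$ with $\mathcal L_{U_j}$ in each cell with $a_j\neq0$. By (4.8) and (4.9), the difference $(\mathcal LW_j^\sharp)\circ\Psi_i-\mathcal L_{U_j}W_j$ is a combination of $W_j$, $\nabla W_j$, $\nabla^2W_j$ and $\partial_tW_j$, with coefficients bounded by $\overline CL^{-1}$. The commutators with $\theta_j$ and the change of variables in the pressure gradient also carry a factor $L^{-1}$. By (4.10), so does the contribution of $h_j$.

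Therefore (4.5), Lemma 4.2 and (4.13) give
$$\mathcal L\mathcal Wz+\nabla\mathcal Pz=-\sum_je^{-y}\theta_j(P\varphi_j)\,a_j+\sum_jR_j,\qquad\|R_j\|\le\overline CL^{-1}d_j,$$
where $R_j$ is supported in $\overline{D_j}$. Thus
$$\mathcal Sz=\Big(\langle z\cdot\nabla\rangle\hat u-\sum_je^{-y}\theta_j\varphi_j\,a_j\Big)+\sum_je^{-y}\theta_j\big((1-P)\varphi_j\big)a_j+\sum_jR_j .$$

We multiply by $z$ and estimate the three terms.

- We have $\theta_j\varphi_j=\theta_j^2(\det G)z_y$ and $\sum_j\theta_j^2=\eta(y/L)^2$. Also $|a_j-a|\le\overline CL^{-1}$ in $D_j$. By (4.3), the first term is therefore bounded pointwise by $C\delta|z|+\overline CL^{-1}e^{-y/2}|z|$, the second summand being present only in the collar. We apply (4.4) to that summand.
- The second term is estimated by (4.14) and (4.4).
- For the third, (4.4) with $\lambda=\kappa$ gives $|\int R_j\cdot z|\le C\kappa^{-1}\|R_j\|\,d_j$.

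Altogether,
$$\Big|\int_0^t\!\!\int_{\Omega^\delta}\mathcal Sz\cdot z\Big|\le C\delta|z|^2_{L^2}+\big(C_*\kappa+\overline CL^{-1}\big)|\nabla z|^2_{L^2},$$
with $C_*$ independent of $c_0$.

We now fix the parameters. Here $\overline CL^{-1}=C\epsilon^{q/2-l}$, with $l$ absolute. We take $q>2l+2$, and then $c_0\le1/(4C_*)$. For small $\nu$ we obtain
$$\Big|\int_0^t\!\!\int_{\Omega^\delta}\mathcal Sz\cdot z\Big|\le C\delta|z|^2_{L^2}+\frac\epsilon2|\nabla z|^2_{L^2}. \tag{4.15}$$

*Step 5: the feedback rule and the estimates.* We return to the original variables, keeping the names $\mathcal W$, $\mathcal P$ and $\mathcal S$. By (4.11) and Lemma 2.1, we may define
$$\mathcal Kv=\big(\mathcal W(1+\mathcal W)^{-1}v\big)\big|_\Gamma .$$
Put $z=(1+\mathcal W)^{-1}v$. Then $v\in\mathcal X$ if and only if $z\in\mathcal X$, and the condition $v|_\Gamma=\mathcal Kv$ means $z|_\Gamma=0$. So (4.1) is equivalent to
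$$\partial_tz+\langle\hat u\cdot\nabla\rangle z-\nu\Delta z+\mathcal Sz+\nabla p_z=f,\quad\operatorname{div}z=0,\quad z|_\Gamma=0,\quad z(0)=v_0. \tag{4.16}$$
By (4.11), the map $z\mapsto\langle\hat u\cdot\nabla\rangle z+\mathcal Sz$ is causal and bounded from $L^2((0,T),H^1_{\rm div})$ into $L^2(Q)$. We compose it with the solution operator of the Stokes system and apply Lemma 2.1. This shows that (4.16) has a unique solution in $\mathcal X$, which is causal in $f$.

Multiply (4.16) by $z$. The transport term vanishes, because $z|_\Gamma=0$. In the original variables, (4.15) bounds the contribution of $\mathcal S$ by $\int_0^t(C|z|_{L^2}^2+\frac\nu2|\nabla z|_{L^2}^2)$. Gronwall's lemma gives
$$\sup_t|z|^2_{L^2}+\nu|\nabla z|^2_{L^2(Q)}\le C\big(|v_0|^2_{L^2}+|f|^2_{L^2(Q)}\big), \tag{4.17}$$
with $C$ independent of $\nu$.

By (4.17), (4.11) and (2.1), both $|z|_{\mathcal X}$ and $|\mathcal Wz|_{\mathcal X}$ are bounded by the data times a fixed power of $\nu^{-1}$. The integral in (4.12) is a trigonometric polynomial with frequencies at most $1/\kappa$. It vanishes at $t=0$, and its $H^1_tL^2_X$-norm is at most $\overline C[\![\mathsf v_j]\!]$. So $|\mathcal Kv|_{C([0,T],C^1(\Gamma))}$ obeys a bound of the same kind.

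Only absolute powers of $\epsilon^{-1}$, $\delta^{-1}$ and $\nu^{-1}$ have been lost. Hence (4.2) holds with an absolute $m_0$. ∎

### 4.3. Miscellaneous remarks

**4.3.1. Structure of the controller.** The feedback is dynamic. Its internal state consists of the solutions of finitely many one-dimensional Orr–Sommerfeld and Squire equations. They are driven by local Fourier coefficients of the normal component of $v-\mathcal Wz$, measured within distance $2\sqrt\delta$ of the wall. No Riccati equation has to be solved.

**4.3.2. Dimension of the controller.** The bound $M\le C\nu^{1-d}$ amounts to a bounded number of actuators per wall element of diameter $\nu$. In [18, Section 4.4.1] an order $\nu^{-d}$ is conjectured for internal controls, and the boundary case is asked about. Our bound concerns the trajectories constructed here, on a finite horizon and with the whole wall actuated. It does not settle that conjecture.

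**4.3.3. Amplification.** For $f=0$, estimates (4.17) and (4.11) give $|v(t)|_{L^2}\le\overline C|v_0|_{L^2}$ on $[0,T]$, where $\overline C=C\nu^{-l/(q+1)}$. Any larger $q$ is admissible, so this power of $\nu^{-1}$ can be made as small as we wish, at the price of a smaller $\beta$. Without feedback, the energy method gives only $e^{CT/\delta}$.

## 5. Stabilization of the Navier–Stokes system

### 5.1. Main Theorem

Let $q$ and $m_0$ be as in Theorem 4.1, and put $m=2m_0+1$. Let $\hat u$ and $\mathcal K$ be given by Theorems 3.1 and 4.1 with $N=m$.

**Theorem 5.1.** *Let $\nu$ be small. Let $v_0\in V$ and $f\in L^2(Q)$ satisfy $|v_0|_{H^1}+|f|_{L^2(Q)}\le\nu^m$. Then system (1.1), with*
$$u(0)=u_0+v_0,\qquad\zeta=\hat u|_\Gamma+\mathcal K(u-\hat u), \tag{5.1}$$
*has a unique strong solution, and*
$$|u-\hat u|_{\mathcal X}+|\mathcal K(u-\hat u)|_{C([0,T],C^1(\Gamma))}\le C\nu^{m_0+1}. \tag{5.2}$$
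*If $u^\nu$ is the solution for $(v_0,f)=(0,0)$, then*
$$|u-u^\nu|_{\mathcal X}\le C\nu^{-m_0}\big(|v_0|_{H^1}+|f|_{L^2(Q)}\big). \tag{5.3}$$

*Proof. Step 1: existence.* The difference $v=u-\hat u$ must solve (4.1) with the force $f-\hat f-\langle v\cdot\nabla\rangle v$. For $v'\in\mathcal X$, let $\Theta(v')$ be the solution of (4.1) with the force $f-\hat f-\langle v'\cdot\nabla\rangle v'$. By (4.2) and (2.2), there is a constant $C_1$ such that
$$|\Theta(v')|_{\mathcal X}\le C_1\nu^{-m_0}\big(\nu^m+|v'|_{\mathcal X}^2\big),$$
$$|\Theta(v')-\Theta(v'')|_{\mathcal X}\le C_1\nu^{-m_0}\big(|v'|_{\mathcal X}+|v''|_{\mathcal X}\big)|v'-v''|_{\mathcal X}.$$
For small $\nu$, the map $\Theta$ is thus a contraction of the ball of radius $2C_1\nu^{m_0+1}$ in $\mathcal X$. Its fixed point solves the problem, and (4.2) gives (5.2).

*Step 2: dependence on the data.* The difference $u-u^\nu$ solves (4.1), with initial value $v_0$ and force
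$$f-\langle(u-\hat u)\cdot\nabla\rangle(u-u^\nu)-\langle(u-u^\nu)\cdot\nabla\rangle(u^\nu-\hat u).$$
By (4.2), (2.2) and (5.2), the last two terms contribute at most $C\nu|u-u^\nu|_{\mathcal X}$, which is absorbed. This proves (5.3).

*Step 3: uniqueness.* Let $\hat u+v$ and $\hat u+v'$ be two strong solutions with the same data. Put $D(t)=\sup_{s\le t}|v(s)-v'(s)|^2_{H^1}$. By (4.2), causality and (2.2),
$$D(t)\le C\nu^{-2m_0}\int_0^t\big(|v|^2_{H^2}+|v'|^2_{H^2}\big)D(s)\,ds .$$
Gronwall's lemma gives $D=0$. ∎

*Proof of the Main Theorem.* Put $\zeta^\nu=u^\nu|_\Gamma$. Since $\mathcal K$ is linear, the control in (5.1) equals $\zeta^\nu+\mathcal K(u-u^\nu)$. Estimates (3.3) and (5.2), with $r=\nu^\beta$, give (1.3) for every solution in Theorem 5.1.

The feedback is normal to $\Gamma$. So, by (3.2), the tangential part of the control is $\chi w_\tau$. Its support has measure at most $C\nu^\beta$, by Lemma 2.3(iii). ∎

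### 5.2. Further properties

**Remark 5.2.** The layer stays attached. By (3.1) and (5.2),
$$u=\bar u-\eta(y/y_0)\,e^{-y/\delta}\,\bar u|_\Gamma+O(\nu^\beta)\qquad\text{in }L^2((0,T),L^\infty(\Omega)).$$
The controls are bounded in $C([0,T],C^1(\Gamma))$, because $|\nabla\chi|\le C/r$ and $|w_\tau|\le Cr$ on $\operatorname{supp}\chi$. By interpolation they tend to zero in $C([0,T],C^s(\Gamma))$ for every $s<1$.

**Remark 5.3.** One may add the same smooth body force to (1.1) and (1.2). One may also let the wall move with a smooth tangential velocity $\gamma$, so that $u|_\Gamma=\gamma+\zeta$ and $u_0|_\Gamma=\gamma(0)$. Lemma 2.2 must then be replaced by the hypothesis that $\bar u(t)-\gamma(t)$ has a zero on $\Gamma$ for each $t$.

Under this hypothesis the proof is the same, with $\bar u-\gamma$ in Lemma 2.3 and $a=(1-\chi)(w_\tau-\gamma)$. For $d=3$ the hypothesis always holds, by the Poincaré–Hopf theorem, unless every component of $\Gamma$ is a torus.

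**Remark 5.4.** The exponent $\beta$ is small, and we have not tried to optimize it. We do not know the best exponent, nor whether the tangential part of the control can be removed.

## Appendix. Proof of Lemma 3.2

Let $\Pi$ be the orthogonal projection of $L^2(\Omega,\mathbb R^d)$ onto the space $H$ of divergence free fields tangent to $\Gamma$. It is bounded on every $H^s$, $s\ge0$.

Suppose first that $g=0$. Put $[\bar u,z]=\langle\bar u\cdot\nabla\rangle z-\langle z\cdot\nabla\rangle\bar u$. This bracket belongs to $H$ whenever $z\in H\cap H^1$. So the problem is equivalent to
$$\partial_tz+[\bar u,z]=\Pi\big(F-2\langle z\cdot\nabla\rangle\bar u\big),\qquad z(0)=0 .$$
The evolution generated by the left-hand side is the push-forward by the flow of $\bar u$. This flow is smooth and preserves volume and $\Gamma$, so the push-forward is bounded on $H\cap H^s$. The right-hand side is bounded on the same space.

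Duhamel's formula therefore gives a unique solution, with $\sup_t|z|_{H^s}\le C_s\sup_t|F|_{H^s}$ for all integers $s\ge1$. Reading the time derivatives from the equation, we obtain
$$\sum_{j\le s}\sup_t|\partial_t^jz|_{H^{s-j}}\le C_s\sum_{j\le s}\sup_t|\partial_t^jF|_{H^{s-j}}. \tag{A.1}$$

For general $g$, let $\theta(t)$ be the harmonic function of zero mean with $\partial_{\mathbf n}\theta=g(t)$. Then $\theta(0)=0$, and elliptic regularity gives
$$\sum_{j\le s+1}\sup_t|\partial_t^j\nabla\theta|_{H^{s+1-j}}\le C_s|g|_{C^{s+1}} .$$
The field $z-\nabla\theta$ solves the previous problem, with $F$ modified by terms of order at most one in $\nabla\theta$. We apply (A.1) with $s=k+2$ and use the embedding $H^2(\Omega)\subset C(\overline\Omega)$. ∎
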